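\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{definition}{\sc Definition}[section]
\newtheorem{theorem}[definition]{\sc Theorem}
\newtheorem{lemma}[definition]{\sc Lemma}
\newtheorem{proposition}[definition]{\sc Proposition}
\newtheorem{remark}[definition]{\sc Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}

\begin{document}

\title[Depinning of the Fukuyama--Lee--Rice equation]{Depinning of the Fukuyama--Lee--Rice equation with piecewise parabolic pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Fukuyama--Lee--Rice equation for a charge-density wave on $\Z^d$, $d\ge2$, with independent uniform phases and the piecewise parabolic pinning potential. For every pinning strength, we prove that the sliding velocity exists and determine the entire velocity--force curve. It is given by an explicit expectation over the cycles of a weighted random spanning forest. In the plane, the velocity above the threshold $F_c$ is shown to be $(F-F_c)^{5/8+o(1)}$, which confirms the predicted depinning exponent. The onset is linear if and only if $d\ge5$.
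\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{charge-density wave} is a periodic modulation of the electron density in a crystal. Impurities hold it in place until the applied field exceeds a threshold, beyond which it slides and carries a current (see~\cite{Gr}). A first caricature of this \emph{depinning transition} is a single particle in a tilted periodic potential, $\dot u=F-\kappa W'(u)$. For the potential
\begin{equation}\label{W}
W(s):=\tfrac12\operatorname{dist}(s,\Z)^2
\end{equation}
and a pinning strength $\kappa>0$, the particle has mean velocity $v>0$ exactly when
\begin{equation}\label{single}
F=\frac\kappa2\coth\frac{\kappa}{2v}.
\end{equation}

The subject of this paper is the spatially extended model of Fukuyama, Lee and Rice~\cite{FL,LR},
\begin{equation}\label{FLR}
\dot u_x=\Delta u_x+F-\kappa W'(u_x-\theta_x),\qquad x\in\Z^d,\ t>0.
\end{equation}
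Here $d\ge2$, $\Delta u_x=\sum_{|y-x|=1}(u_y-u_x)$, the potential is \eqref{W}, and the phases $\theta_x$ are independent and uniform on $[0,1)$. The basic problem is to determine the velocity $V(F)=\lim_{t\to\infty}u_x(t)/t$. One expects that
$$
V(F)\approx(F-F_c)^\beta\quad\mbox{ as }\ F\downarrow F_c,
$$
where $F_c$ is the threshold and the exponent $\beta$ does not depend on $\kappa$. The predicted values are $\beta=5/8$ for $d=2$ and $\beta=1$ above four dimensions.

Equation \eqref{FLR} preserves order, so barriers are a natural tool. To see an exponent, however, one needs barriers that remain accurate arbitrarily close to a threshold which is not known beforehand. We use exact travelling waves in finite boxes. Although these are complicated functions of the phases, \emph{their distribution can be computed}: the map from a wave to the phases that produce it has a Jacobian which is a sum over spanning trees. This leads to the velocity--force law
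\begin{equation}\label{law}
F=\E\left[\frac{\lfloor v\ell\rfloor+\frac12}{\ell}\right].
\end{equation}
The random variable $\ell$ is the total delay around a cycle in a weighted spanning forest, and its law depends only on $d$ and $\kappa$. Thus $\beta$ is determined by the tail of $\ell$. The forest has edges of unbounded range and is not planar even when $d=2$, so the known results on loop-erased random walks do not apply to it directly. A second part of our work is to show that it has the same tail exponent as the planar uniform spanning tree.

Section \ref{S:rev} reviews the predictions and earlier rigorous work. In Section \ref{S:law}, we define $\ell$ and state \eqref{law} precisely (Theorem \ref{T:law}). In Section \ref{S:cp}, we rewrite \eqref{FLR} as a threshold problem with memory and prove a comparison principle. Section \ref{S:tw} constructs the travelling waves and identifies their law. Section \ref{S:long} uses them to prove Theorem \ref{T:law}, and Section \ref{S:crit} derives the behavior near the threshold (Theorem \ref{T:crit}). Two estimates are proved in the appendices: the self-averaging of the pinning force in Appendix \ref{A:av}, and the planar tail of $\ell$ in Appendix \ref{A:pl}.

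\medskip\noindent
{\bf Notation.} We write $|\cdot|$ for the Euclidean norm or for cardinality, and set
\begin{gather*}
B(x,r):=\{y\in\Z^d:|y-x|<r\},\qquad B_r:=B(0,r),\\
\Lambda_L:=\{x\in\Z^d:\max\nolimits_i|x_i|<L\}\quad(L\in\mathbb N).
\end{gather*}
The first unit vector is $\mathbf e$. The sawtooth function $\sigma(s):=s-\lfloor s\rfloor-\frac12$ is $1$-periodic and odd off $\Z$. Positive constants $c,C$ may change from line to line. They depend only on $d$, $\kappa$ and auxiliary exponents, and in particular never on $v$ or $F$.

\section{Depinning of charge-density waves}\label{S:rev}

\subsection{Predictions}
Fisher~\cite{Fi} proposed to regard depinning as a critical phenomenon. Narayan and Fisher~\cite{NF} carried out a renormalization group analysis starting from a potential with cusped maxima, such as \eqref{W}. They found the upper critical dimension to be four, and $\beta=z/2$ with a dynamic exponent $z=2-(4-d)/3+\cdots$. Narayan and Middleton~\cite{NM} related a singular limit of the model, discrete in time and phase, to the abelian sandpile. For the latter, $z=5/4$ in the plane according to Majumdar and Dhar~\cite{MD}. Assuming that the differential equation has the same exponents, this gives $\beta=5/8$; the numerical value quoted in~\cite{NM} is $0.64\pm0.03$. Field-theoretic arguments identifying $z$ with the dimension of loop-erased random walk were given in~\cite{FLW,WF}.

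\subsection{Order preservation and exact results}
Order preservation for \eqref{FLR} is Middleton's no-passing rule~\cite{Mi}. For interfaces among random obstacles, pinning at small forces is proved in~\cite{DDS}, and positive speed at large forces, or under a finite-size condition, in~\cite{DS,BT}. Closest to our setting are the results of Kaspar and Mungan~\cite{KM}, who found the threshold configuration and the avalanches of a one-dimensional model derived from \eqref{W} at strong pinning. Their results concern the pinned phase. We are not aware of an earlier rigorous determination of the velocity, or of $\beta$, for \eqref{FLR} with $d\ge2$.

\subsection{Spanning trees}
Our Jacobian computation has a static precursor in the determinant formulas of Dhar~\cite{Dh} and Gabrielov~\cite{Ga} for recurrent sandpile configurations. The relation between erased loops and spanning graphs with one cycle appears in~\cite{LeP}. The exponent $5/4$ of planar loop-erased random walk is due to Kenyon~\cite{Ke}, and Masson~\cite{Ma} extended it to symmetric walks with \emph{bounded} steps. We pass to our unbounded steps by means of Cao's theorem on partial loop erasure~\cite{Cao}.

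\section{The velocity--force law}\label{S:law}

Since $W'$ is discontinuous, we allow either neighboring well to act at a cusp.

\begin{definition}\label{D:sol}
A \emph{solution} of \eqref{FLR} is a family of locally absolutely continuous functions $u_x:[0,\infty)\to\R$, bounded on $\Z^d\times[0,T]$ for each $T$, for which there are measurable functions $n_x$ with
$$
n_x(t)\in\theta_x+\Z,\qquad|n_x(t)-u_x(t)|\le\tfrac12\quad\mbox{ for all }\ t\ge0
$$
and
\begin{equation}\label{lin}
\dot u_x=\Delta u_x+F-\kappa(u_x-n_x)\quad\mbox{ for a.e. }\ t>0.
\end{equation}
\end{definition}

Every bounded initial datum admits a solution. Indeed, one can iterate Duhamel's formula for \eqref{lin} with $n_x=\theta_x+\lfloor u_x-\theta_x+\frac12\rfloor$, starting from $\|u(0)\|_\infty+(|F|+\kappa/2)t$. The iterates decrease, and their limit is a solution because $\lfloor\cdot\rfloor$ is right-continuous. Uniqueness will not be needed.

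Let $X_s$ be the continuous-time walk with generator $\Delta$ started at $0$, and let $\tau$ be an independent exponential time of rate $\kappa$. Put $\xi:=X_\tau$. The pair $(\xi,\tau)$ has the density $\mu$, and $\xi$ has the law $J$, where
$$
\mu(z,s):=\kappa e^{-\kappa s}\P(X_s=z),\qquad J(z):=\int_0^\infty\mu(z,s)\,\d s.
$$
The kernel $J$ is positive and symmetric, and it has exponential tails. As a convolution operator, $J=\kappa(\kappa-\Delta)^{-1}$.

Join every two distinct points $x,y\in\Z^d$ by an edge of conductance $J(y-x)$. For a finite set $\Lambda$, identify all points outside $\Lambda$ to one \emph{root}. Let $\T_\Lambda$ be a spanning tree of the resulting network, chosen with probability proportional to the product of its conductances. We use the following standard facts (see~\cite{BLPS} and~\cite[Chapters 4 and 10]{LP}).
\begin{enumerate}
\item[(T1)] Identifying vertices makes the tree stochastically smaller. Hence, as $\Lambda\uparrow\Z^d$, the edges of $\T_\Lambda$ inside $\Lambda$ increase in law to a translation-invariant forest $\T$.
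\item[(T2)] Wilson's algorithm with step law $J$ generates $\T_\Lambda$ and $\T$. For $\T$, it is rooted at infinity if $d\ge3$ and at any vertex if $d=2$.
\item[(T3)] For increasing events $A_i$ depending on disjoint sets of edges, $\P(\bigcap A_i)\le\prod\P(A_i)$.
\item[(T4)] The probability of an edge is its conductance times the effective resistance $R_{\rm eff}$ between its ends.
\end{enumerate}
Since $J(\mathbf e)>0$, effective resistances are at most $C$ times those of the nearest-neighbor lattice. In particular, the edge $xy$ has probability at most $C|y-x|J(y-x)$.

Given the forest, assign to each of its edges $xy$ an independent \emph{delay} with density $\mu(y-x,\cdot)/J(y-x)$. Let $D(x,y)$ be the total delay of the path from $x$ to $y$ in $\T$, with $D(x,y)=\infty$ if there is no such path. Taking $(\xi,\tau)$ independent of $\T$, define the law of $\ell\in(0,\infty]$ by
\begin{equation}\label{ell}
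\E f(\ell):=\kappa\,\E\big[\tau f\big(\tau+D(0,\xi)\big)\big].
\end{equation}
Finally, for $v\ge0$ set
\begin{equation}\label{Phi}
\Phi(v):=\E\left[\frac{\lfloor v\ell\rfloor+\frac12}{\ell}\right]=v-\E\left[\frac{\sigma(v\ell)}{\ell}\right],\qquad F_c:=\Phi(0)=\E\left[\frac1{2\ell}\right].
\end{equation}
When $\ell=\infty$, the three integrands are understood as $v$, $0$ and $0$.

By \eqref{ell}, $\E[1/\ell]\le\kappa$ and the law of $\ell$ has a density on $(0,\infty)$. This density is positive, owing to the event $\xi=0$. It follows that $0<F_c\le\kappa/2$ and that $\Phi$ is a continuous, strictly increasing bijection from $[0,\infty)$ onto $[F_c,\infty)$.

\begin{theorem}[Velocity--force law]\label{T:law}
Let $d\ge2$, $\kappa>0$ and $F\ge0$. Almost surely, the following holds for every solution of \eqref{FLR} and every $x\in\Z^d$.
\begin{enumerate}
\item[(i)] If $F<F_c$, then $\sup_{t\ge0}|u_x(t)|<\infty$.
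\item[(ii)] If $F\ge F_c$, then $\displaystyle\lim_{t\to\infty}\frac{u_x(t)}t=V(F):=\Phi^{-1}(F)$.
\end{enumerate}
\end{theorem}

\begin{remark}{\rm
The initial datum may depend on the phases. Negative forces are covered by the symmetry $(u,\theta,F)\mapsto(-u,-\theta,-F)$. For a single particle, $\xi=0$ and $\ell$ has the density $\kappa^2se^{-\kappa s}$, so that \eqref{Phi} reduces to \eqref{single}.
}\end{remark}

\section{Reformulation and comparison principle}\label{S:cp}

For a function $z$ on $\Z^d\times\R$, write
$$
(\mu*z)_x(t):=\E\,z_{x+\xi}(t-\tau).
$$
Let $u$ be a solution and fix $v>0$. For $t<0$, define
$$
u(t):=u(0)+vt,\qquad n(t):=u(t)+\kappa^{-1}\big(v-\Delta u(0)-F\big).
$$
Then \eqref{lin} holds for a.e.\ $t\in\R$, and Duhamel's formula gives $u=F/\kappa+\mu*n$. Therefore
\begin{equation}\label{ref}
\big|n_x(t)-F/\kappa-(\mu*n)_x(t)\big|\le\tfrac12\quad\mbox{ for }\ x\in\Z^d,\ t\ge0.
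\end{equation}
Moreover, there is an integer $M$, depending on $u(0)$, $F$ and an upper bound for $v$, such that
\begin{equation}\label{past}
|n_x(t)-vt|\le M\quad\mbox{ for }\ x\in\Z^d,\ t<0.
\end{equation}

The next lemma will be applied to the difference of two functions that satisfy \eqref{ref} with different forces.

\begin{lemma}[Comparison principle]\label{L:cp}
Let $\Lambda$ be finite, $\eps>0$ and $Q:=\Lambda\times[0,T]$. Suppose that a measurable function $z$ on $\Z^d\times(-\infty,T]$ is nonpositive outside $Q$, is bounded and integer-valued on $Q$, and satisfies $z\le1-\eps+\mu*z$ on $Q$. Then $z\le0$.
\end{lemma}

\begin{proof}
Let $K\ge1$ be an upper bound for $z$. Suppose that $z\le0$ at all times before $t_0$, which is true for $t_0=0$. At times $t<t_0+\eps/(\kappa K)$ we then have $\mu*z<\eps$. Hence $z<1$ on $Q$ at these times, and so $z\le0$. Repeating this step exhausts $[0,T]$.
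\end{proof}

\section{Travelling waves and spanning trees}\label{S:tw}

Fix $\Lambda=\Lambda_L$, $v>0$ and $\delta\in\R$. Set
$$
F':=\Phi(v)-\delta,\qquad q(x):=\frac{\delta}{2d}|x|^2,\qquad
b_x:=\begin{cases}\theta_x&\mbox{ if }x\in\Lambda,\\ q(x)&\mbox{ if }x\notin\Lambda.\end{cases}
$$
We look for a wave
$$
w_x(t)=b_x+\lfloor vt+\phi_x\rfloor,\qquad\phi=0\ \mbox{ outside }\Lambda,
$$
which satisfies
\begin{equation}\label{wave}
\big|w_x(t)-F'/\kappa-(\mu*w)_x(t)\big|\le\tfrac12\quad\mbox{ for }\ x\in\Lambda,\ t\in\R.
\end{equation}
Let $D_x$ be the total delay from $x$ to the root in $\T_\Lambda$, with $D_x=0$ outside $\Lambda$. We write $\E'$ for the expectation over $(\xi,\tau)$ alone.

\begin{proposition}[Law of the wave]\label{P:wave}
There is a function $\phi=\phi(\theta)$ for which \eqref{wave} holds and $(\phi_x\bmod1)_{x\in\Lambda}$ has the law of $(-vD_x\bmod1)_{x\in\Lambda}$. The function $h:=b+\phi-q$ vanishes outside $\Lambda$ and satisfies
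\begin{equation}\label{h}
(I-J)h=\bar S-S\quad\mbox{ in }\Lambda,
\end{equation}
where $S_x:=\E'\sigma(\phi_{x+\xi}-\phi_x-v\tau)$ and $\bar S:=(\Phi(v)-v)/\kappa$.
\end{proposition}

\begin{proof}
Define $A:\R^\Lambda\to\R^\Lambda$ and $g\in\R^\Lambda$ by
$$
A_x(\phi):=-\E'\lfloor\phi_{x+\xi}-\phi_x-v\tau\rfloor,\qquad g:=F'/\kappa+\tfrac12-(I-J)b.
$$
The equation $A(\phi)=g$ says that $F'/\kappa+\frac12+(\mu*w)_x=w_x$ at every time when $vt+\phi_x\in\Z$. Between two such times, $w_x$ is constant, while $(\mu*w)_x$ increases monotonically by one. Hence $A(\phi)=g$ implies \eqref{wave}.

For $z\ne0$, let $\varrho_z$ be the $1$-periodic density of $v\tau\bmod1$ on the event $\xi=z$. It is positive, and it is continuous because $\mu(z,0)=0$. The same holds for the sum of these densities over $x+z\notin\Lambda$, when $x\in\Lambda$. The event $\xi=0$ contributes only a constant to $A_x$. Thus $A$ is of class $C^1$, with
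$$
\frac{\partial A_x}{\partial\phi_y}=-\varrho_{y-x}(\phi_y-\phi_x)\quad(y\ne x),\qquad
\frac{\partial A_x}{\partial\phi_x}=\sum_{y\in\Z^d\setminus\{x\}}\varrho_{y-x}(\phi_y-\phi_x).
$$
The matrix-tree theorem for directed graphs gives
\begin{equation}\label{jac}
\det A'(\phi)=\sum_T\prod_{x\in\Lambda}\varrho_{T(x)-x}(\phi_{T(x)}-\phi_x)>0,
\end{equation}
where $T$ runs over the spanning trees and $T(x)\in\Z^d$ is the next point on the way from $x$ to the root.

Let $J_\Lambda$ be the restriction of the matrix $J$ to $\Lambda$. The matrix $I-J_\Lambda$ is invertible, and
$$
A(\phi+m)=A(\phi)+(I-J_\Lambda)m\quad\mbox{ for }\ m\in\Z^\Lambda.
$$
So $A$ is a proper local diffeomorphism of $\R^\Lambda$, and hence a diffeomorphism. We take $\phi:=A^{-1}(g)$. The map $A$ descends to a diffeomorphism of tori
$$
\R^\Lambda/\Z^\Lambda\longrightarrow\R^\Lambda/(I-J_\Lambda)\Z^\Lambda.
$$
Since $g$ is a deterministic translate of $-(I-J_\Lambda)\theta$, it is uniform on the second torus. Consequently, $\phi\bmod1$ has a density proportional to \eqref{jac}.

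For fixed $T$, the map $\phi\mapsto(\phi_{T(x)}-\phi_x)_{x\in\Lambda}$ preserves the volume of $\R^\Lambda/\Z^\Lambda$. The term of $T$ in \eqref{jac} therefore has total mass $\prod_xJ(T(x)-x)$. After normalization, it makes the differences $\phi_{T(x)}-\phi_x$ independent, each distributed modulo one as $v$ times the delay of the edge. This is the asserted law.

Finally, $A(\phi)=g$ and $\E\tau=1/\kappa$ give
$$
(I-J)(b+\phi)=(F'-v)/\kappa-S\quad\mbox{ in }\Lambda.
$$
Since $\E|\xi|^2=2d/\kappa$, we have $(I-J)q=-\delta/\kappa$, and \eqref{h} follows.
\end{proof}

The constant $\Phi(v)$ is chosen so that the right-hand side of \eqref{h} averages to zero. This is a consequence of a telescoping identity around the cycles of $\T_\Lambda$ (see \eqref{tel}), and it leads to the following estimate, proved in Appendix \ref{A:av}.

\begin{proposition}[Self-averaging]\label{P:av}
There are $\eps_0\in(0,1)$ and $C$, depending only on $d$ and $\kappa$, such that
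$$
\P\big(\|h\|_\infty>L^{2-\eps_0}\big)\le CL^{-\eps_0}\quad\mbox{ for all }\ L\ge2,\ v>0,\ \delta\in\R.
$$
\end{proposition}

The wave is therefore close to a moving paraboloid, since
\begin{equation}\label{close}
|w_x(t)-vt-q(x)|\le\|h\|_\infty+1\quad\mbox{ for all }\ x\in\Z^d,\ t\in\R.
\end{equation}

\section{Long-time behavior of solutions}\label{S:long}

We now compare a solution with waves in a sequence of nested boxes.

\begin{proof}[Proof of Theorem \ref{T:law}]
For the moment let $F$ be any real number, and suppose that $F\le\Phi(v)-\delta$ for some $v,\delta>0$. Set
$$
L_j:=2^j,\qquad a_j:=2L_j^{2-\eps_0}+3,\qquad\delta_j:=\frac\delta2+2d\sum_{i>j}\frac{a_i}{L_{i-1}^2}.
$$
Choose $j_0\ge1$, depending on $\delta$ but not on $v$, so that $\delta_j<\delta$ for $j\ge j_0$. Let $w^j,h^j,q_j$ be the functions of Section \ref{S:tw} for the parameters $(L_j,v,\delta_j)$. By Proposition \ref{P:av}, the event
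$$
G_k:=\big\{\|h^j\|_\infty\le L_j^{2-\eps_0}\ \mbox{ for all }j\ge k\big\}
$$
has probability at least $1-C2^{-\eps_0k}$. We claim that on $G_k$, with $k\ge j_0$, every solution satisfies
\begin{equation}\label{upper}
n_x(t)\le vt+M+q_k(x)+a_k\quad\mbox{ for all }\ x\in\Z^d,\ t\ge0.
\end{equation}

Fix $T>0$ and put $m(x):=\sup_{t\le T}(n_x(t)-vt-M)$. This function is bounded, so $m\le q_j$ outside $\Lambda_{L_j}$ for all large $j$. Suppose that this holds for some $j\ge k$, and consider
$$
z:=n-w^j-M-\lceil\|h^j\|_\infty\rceil-1.
$$
By \eqref{past}, \eqref{close} and $q_j\ge0$, it is nonpositive outside $\Lambda_{L_j}\times[0,T]$ up to time $T$. Inside, it is integer-valued, and \eqref{ref} and \eqref{wave} give
$$
z\le1-(\delta-\delta_j)/\kappa+\mu*z.
$$
Lemma \ref{L:cp} yields $z\le0$. Using \eqref{close} again, we obtain $m\le q_j+a_j$ on all of $\Z^d$. Since $q_{j-1}(x)-q_j(x)=a_j|x|^2/L_{j-1}^2$, it follows that $m\le q_{j-1}$ outside $\Lambda_{L_{j-1}}$. Downward induction gives $m\le q_k+a_k$, and \eqref{upper} follows because $T$ is arbitrary.

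Letting $k\to\infty$, we see that almost surely every solution satisfies
$$
\limsup_{t\to\infty}u_x(t)/t\le v\quad\mbox{ if }\ v>0\mbox{ and }\Phi(v)>F.
$$
If instead $F\ge\Phi(v)+\delta$, take the waves with parameters $(L_j,v,-\delta_j)$ and exchange the roles of $n$ and $w^j$. The same argument applies, since \eqref{ref}, \eqref{past}, \eqref{wave} and \eqref{close} are two-sided. Thus almost surely every solution satisfies
$$
\liminf_{t\to\infty}u_x(t)/t\ge v\quad\mbox{ if }\ v>0\mbox{ and }\Phi(v)<F.
$$

Next let $F<F_c$. We may use $\delta=F_c-F$ for all the velocities $v=1/i$, $i\in\mathbb N$, and then $M$, $q_k$ and $a_k$ do not depend on $i$. By Fatou's lemma, with probability at least $1-C2^{-\eps_0k}$ the event $G_k$ occurs for infinitely many $i$. In that case \eqref{upper} holds with $v=0$. Hence almost surely each $u_x$ is bounded above. By symmetry, each $u_x$ is bounded below when $F>-F_c$.

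This proves (i), and also shows that $\liminf u_x(t)/t\ge0$ for $F\ge0$. Assertion (ii) follows by applying the two bounds above to all rational $v>0$.
\end{proof}

\section{Behavior near the threshold}\label{S:crit}

\begin{theorem}[Depinning exponent]\label{T:crit}
For every $\kappa>0$ and $d\ge2$, one has $V(F)\ge F-F_c$ for all $F\ge F_c$. As $F\downarrow F_c$, the following holds.
\begin{enumerate}
\item[(i)] If $d=2$, then $V(F)=(F-F_c)^{5/8+o(1)}$.
\item[(ii)] If $d=3$ or $d=4$, then $V(F)/(F-F_c)\to\infty$.
\item[(iii)] If $d\ge5$, then $\P(\ell=\infty)>0$ and $V(F)/(F-F_c)\to1/\P(\ell=\infty)$.
\end{enumerate}
\end{theorem}

The planar case rests on the following estimate, proved in Appendix \ref{A:pl}.

\begin{proposition}\label{P:tail}
If $d=2$, then $\P(\ell\ge s)=s^{-3/5+o(1)}$ as $s\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:crit}]
We have $\Phi(v)-F_c=\E[\lfloor v\ell\rfloor/\ell]$, and $s/2\le\lfloor s\rfloor\le s$ for $s\ge1$. Hence
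\begin{equation}\label{two}
\frac v2\,\P(\ell\ge1/v)\le\Phi(v)-F_c\le v\,\P(\ell\ge1/v).
\end{equation}
The upper bound gives $V(F)\ge F-F_c$. For $d=2$, Proposition \ref{P:tail} turns \eqref{two} into $\Phi(v)-F_c=v^{8/5+o(1)}$, which is (i).

Since also $\Phi(v)-F_c\ge v\,\P(\ell=\infty)$, we have
$$
\lim_{v\downarrow0}\frac{\Phi(v)-F_c}{v}=\P(\ell=\infty).
$$
As $J$ is positive, this limit vanishes if and only if $\T$ is almost surely connected. By the intersection criterion of~\cite[\S9]{BLPS} and~\cite{LPS}, the wired forest of a transient translation-invariant network is almost surely connected if and only if the Green function of its walk is not square summable. For $d\ge3$, our Green function is
$$
(I-J)^{-1}=I+\kappa(-\Delta)^{-1}.
$$
It decays like $|x|^{2-d}$, and so is square summable exactly when $d\ge5$. This proves (ii) and (iii).
\end{proof}

\begin{remark}{\rm
For $d=3,4$, the estimate \eqref{two} reduces the exponent and its logarithmic correction to the tail of $\ell$, which we do not determine. Our method also uses the linearity of $W'$ between cusps, and it does not cover the cosine potential.
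}\end{remark}

\appendix

\section{Proof of Proposition \ref{P:av}}\label{A:av}

By Proposition \ref{P:wave}, we may assume that $S_x=\E'\sigma(v(D_x-D_{x+\xi}-\tau))$. Put $N:=|\Lambda|$, and let $\gamma_x$ be the set of points of $\Lambda$ on the path from $x$ to the root in $\T_\Lambda$. We have
\begin{equation}\label{depth}
\E|\gamma_x|\le CNL^{-1/2}.
\end{equation}
For $d\ge3$, this follows from (T2), since the walk leaves $\Lambda$ after at most $CL^2$ steps on average. For $d=2$, Lemma \ref{L:conn}(ii) below, whose proof does not use this appendix, gives
$$
\P(y\in\gamma_x)\le C(\log L)\big(1+\min\{|y-x|,\operatorname{dist}(y,\Lambda^c)\}\big)^{-2/3},
$$
and \eqref{depth} follows by summing over $y$.

\subsection{Averaging against Lipschitz functions}

\begin{lemma}\label{L:test}
Let $K\ge1$. Suppose that $\chi:\Z^d\to[-1,1]$ vanishes outside $\Lambda$ and has Lipschitz constant at most $K/L$. Then
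$$
\E\Big|\sum_x\chi_x(S_x-\bar S)\Big|\le CKNL^{-1/(8d)}.
$$
\end{lemma}

\begin{proof}
By \eqref{ell} and \eqref{Phi},
\begin{equation}\label{Sbar}
\bar S=-\E\big[\tau\,\sigma(v\lambda)/\lambda\big],\qquad\lambda:=\tau+D(0,\xi).
\end{equation}
The event $\xi=0$ contributes the same constant to $S_x$ and to $\bar S$. We discard it from both.

A \emph{bond} $e$ is an edge $xy$ meeting $\Lambda$, together with a delay $t_e>0$. Equip the set of bonds with the measure $\d e:=\mu(y-x,t_e)\,\d t_e$, summed over unordered pairs. Write $|e|:=|x-y|$ and $\chi_e:=(\chi_x+\chi_y)/2$. Adding $e$ to $\T_\Lambda$ creates one cycle, which may consist of two parallel bonds or pass through the root. Let $\lambda_e$ be its total delay, and put
\begin{align*}
s_e&:=\sigma\big(v(D_x-D_y-t_e)\big)+\sigma\big(v(D_y-D_x-t_e)\big),\\
\bar s_e&:=-2t_e\,\sigma(v\lambda_e)/\lambda_e.
\end{align*}
Both are bounded by one in absolute value. Since $\int(1+|e|)\,\d e\le CN$,
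\begin{equation}\label{bonds}
\sum_x\chi_xS_x=\int\chi_es_e\,\d e+O(KN/L).
\end{equation}
Fix an integer $R\ge1$.

\smallskip
\emph{Step 1: replacing $s_e$ by $\bar s_e$.} The joint weight of a tree and an additional bond is proportional to the product of the weights of all their bonds. It therefore depends only on their union $H$. Writing $\mathcal C(H)$ for the cycle of $H$, we obtain a measure $\d H$ such that
\begin{equation}\label{swap}
\E\int f(\T_\Lambda,e)\,\d e=\int\sum_{e\in\mathcal C(H)}f(H-e,e)\,\d H
\end{equation}
for all integrable $f$.

Number the bonds of $\mathcal C(H)$ consecutively as $e_1,\dots,e_k$, starting at the vertex nearest to the root. Put $T_i:=t_{e_1}+\dots+t_{e_i}$. In the tree $H-e_i$, the delays from the two ends of $e_i$ to the root differ by $T_{i-1}-(T_k-T_i)$. Hence, for almost every $H$,
\begin{equation}\label{tel}
s_{e_i}(H-e_i)=\sigma\big(v(2T_{i-1}-T_k)\big)-\sigma\big(v(2T_i-T_k)\big).
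\end{equation}
These terms telescope to $-2\sigma(vT_k)$, which is also the sum of the $\bar s_{e_i}$. Thus the sum of $s_e-\bar s_e$ is zero over the whole cycle, and at most two in absolute value over any interval of indices.

If $k\le2R$, regard the cycle as a single arc. Otherwise, split $e_1,\dots,e_k$ into consecutive arcs of between $R$ and $2R$ bonds. Every arc $I$ then satisfies
\begin{equation}\label{arc}
\Big|\sum_{e\in I}(s_e-\bar s_e)(H-e)\Big|\le2|I|/R.
\end{equation}

Set $Z(T):=\int\chi_e(s_e-\bar s_e)(T)\,\d e$, so that $|Z|\le CN$. Let $P(T,e)$ be the number of points whose path to the root in $T$ contains an end of $e$ lying in $\Lambda$. For $e,e'\in I$, a point has different paths to the root in $H-e$ and $H-e'$ only if it lies in a subtree hanging from a vertex of the arc between $e$ and $e'$. The quantities $s$ and $\bar s$ at a bond depend only on the paths from its two ends, and the bonds at any point have total measure at most one. Therefore
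$$
|\chi_eZ(H-e)-\chi_{e'}Z(H-e')|\le C\sum_{e''\in I}\Big(\frac{KN}L|e''|+P(H-e'',e'')\Big).
$$

Apply \eqref{swap} to $\E Z^2=\E\int\chi_e(s_e-\bar s_e)Z\,\d e$. On each arc, replace $\chi_eZ(H-e)$ by its value at the first bond, and use \eqref{arc} and the last display. Applying \eqref{swap} backwards, we get
\begin{align}
\E Z^2&\le C\Big(\frac{N^2}R+\frac{RKN^2}L+R\sum_{x\in\Lambda}\E|\gamma_x|\Big)\notag\\
&\le CKN^2\big(R^{-1}+RL^{-1/2}\big),\label{Z}
\end{align}
where the second line uses \eqref{depth}.

\smallskip
\emph{Step 2: localization.} Define the \emph{span} of a cycle as the sum of $|e|$ over its bonds. Let $\bar s_e^R:=\bar s_e$ if the cycle of $e$ avoids the root and has span at most $R$, and let $\bar s^R_e:=0$ otherwise.

On a cycle of span greater than $R$, we have $\sum|\bar s_e|\le1\le\sum|e|/R$. On a cycle through the root with span at most $R$, we have $|\chi_e|\le KR/L$. So \eqref{swap} gives
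\begin{equation}\label{loc}
\E\int|\chi_e|\,|\bar s_e-\bar s^R_e|\,\d e\le CN(1/R+KR/L).
\end{equation}

The same truncation changes \eqref{Sbar} by at most $C/R$. Indeed, the weight of a cycle does not depend on which of its bonds is the added one, and this property passes from $\T_\Lambda$ to $\T$. Let $k$ be the number of bonds in the cycle closed by $(\xi,\tau)$, and let $G$ be the event that this cycle exists and has span greater than $R$. Averaging over the added bond and using translation invariance gives
$$
\E[\tau/\lambda;G]=\E[1/k;G]\le R^{-1}\E[\mathrm{span}/k;G]\le R^{-1}\E|\xi|.
$$

\smallskip
\emph{Step 3: the local sum.} Put $Z_R:=\int\chi_e\bar s^R_e\,\d e$. Each edge of the tree, and each delay, affects $Z_R$ by at most $CR^d$. Given the tree, the Efron--Stein inequality bounds the variance of $Z_R$ by $CR^{2d}N$. By~\cite{PP}, a function of a weighted random spanning tree with $N$ edges that is $a$-Lipschitz in the Hamming distance has variance at most $Ca^2N$. Applying this to the conditional mean of $Z_R$ gives
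\begin{equation}\label{var}
\operatorname{Var}Z_R\le CR^{2d}N.
\end{equation}

By (T1), we can couple the forests so that every edge of $\T_\Lambda$ inside $\Lambda$ belongs to $\T$, with the same delay. The forest $\T$ has at most $N$ edges inside $\Lambda$. Hence the number of its extra edges there is at most the number of edges of $\T_\Lambda$ at the root, whose mean is at most $CN/L$ by (T4). Bonds within distance $R$ of $\Lambda^c$ contribute at most $CKRN/L$. Together with Step 2, this yields
\begin{equation}\label{mean}
\Big|\E Z_R-\bar S\sum_x\chi_x\Big|\le CN(R^d/L+KR/L+1/R).
\end{equation}
The lemma follows from \eqref{bonds} and \eqref{Z}--\eqref{mean} with $R=\lceil L^{1/(4d)}\rceil$.
\end{proof}

\subsection{The uniform bound}
Put $f:=\bar S-S$, so that $|f|\le1$, and let $U:=Jh$. Since $(\kappa-\Delta)U=\kappa h$, equation \eqref{h} gives
$$
h=U+f\ \mbox{ and }\ -\Delta U=\kappa f\ \mbox{ in }\Lambda,\qquad\Delta U=\kappa U\ \mbox{ outside }\Lambda.
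$$
Let $U^0$ solve $-\Delta U^0=\kappa f$ in $\Lambda$ and vanish outside, and let $m:=\sup_{\Lambda^c}|U|<\infty$. The maximum principle gives $|U-U^0|\le m$. Comparison with $\kappa(L^2-x_i^2)/2$ gives $|U^0|\le CL$ next to $\Lambda^c$. The equation outside $\Lambda$ now implies $(2d+\kappa)m\le2d(m+CL)$. Hence
$$
\|h\|_\infty\le\|U^0\|_\infty+CL.
$$

The Dirichlet eigenfunctions of $-\Delta$ in $\Lambda$ are
$$
\chi^j(x)=\prod_{i=1}^d\sin\frac{\pi j_i(x_i+L)}{2L},\qquad j\in\{1,\dots,2L-1\}^d.
$$
They have eigenvalues at least $c|j|^2/L^2$ and squared $\ell^2$ norm $L^d$. Extended by zero, they have Lipschitz constants at most $C|j|/L$. Use Lemma \ref{L:test} for $|j|\le K$ and Parseval's identity for the other modes. This gives
$$
\E\|U^0\|_2\le CL^{2+d/2}\big(K^{d+1}L^{-1/(8d)}+K^{-2}\big)\le CL^{2+d/2-c},
$$
if $K$ is a small power of $L$.

The heat kernel at time $t$ has $\ell^2$ norm at most $Ct^{-d/4}$, so Duhamel's formula gives
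$$
\|U^0\|_\infty\le Ct^{-d/4}\|U^0\|_2+\kappa t.
$$
Taking $t=L^{2-c'}$ with $c'$ small, we obtain $\E\|h\|_\infty\le CL^{2-2\eps_0}$ for some $\eps_0\in(0,1/2]$. Markov's inequality completes the proof. \qed

\section{Proof of Proposition \ref{P:tail}}\label{A:pl}

Throughout this appendix, $d=2$ and $\alpha\in(0,3/4)$ is arbitrary.

\subsection{Partial loop erasure}
Attach a pendant vertex $\hat x$ to each $x\in\Z^2$. Consider the chain that moves from $x$ to each lattice neighbor with probability $1/(4+\kappa)$, moves from $x$ to $\hat x$ with probability $p:=\kappa/(4+\kappa)$, and returns from $\hat x$ to $x$. Let it spend an exponential time of rate $4+\kappa$ at each visit to a lattice point, and no time at pendant vertices. The displacements and durations between successive visits to pendant vertices are then independent copies of $(\xi,\tau)$.

By (T2), a branch of our tree, together with its delays, is obtained from this chain by chronologically erasing only the loops based at pendant vertices. We call the result the \emph{partial loop erasure}. The next lemma is a case of the theorem of Cao~\cite{Cao}, and we include a short proof.

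Stop the chain when it leaves a set $\Omega$ whose Green function $G_\Omega$ is finite. For a finite set $E\subset\Omega$, put $\mathsf F_\Omega(E):=\det(G_\Omega(x,y))_{x,y\in E}$. For disjoint sets, Schur's formula gives
\begin{equation}\label{schur}
\mathsf F_\Omega(E\cup E')=\mathsf F_\Omega(E)\,\mathsf F_{\Omega\setminus E}(E').
\end{equation}
Let $\mathsf p(\eta)$ be the product of the transition probabilities along a path $\eta$, and let $M(\eta)$ be the set of its pendant vertices in $\Omega$. The paths with partial loop erasure $\eta$ arise by inserting, at each vertex of $M(\eta)$, a loop that avoids the earlier ones. Their total weight is therefore
\begin{equation}\label{weight}
\mathsf p(\eta)\,\mathsf F_\Omega(M(\eta)).
\end{equation}

\begin{lemma}\label{L:cao}
The ordinary loop erasure of the partial loop erasure has the same law as the ordinary loop erasure of the chain.
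\end{lemma}

\begin{proof}
We sum \eqref{weight} over those $\eta$ whose loop erasure is a given path $\gamma=(x_0,\dots,x_k)$ with $x_k\notin\Omega$. Such a path consists of a loop $\omega$ at $x_0$, the step to $x_1$, and a path $\eta'$ that avoids $x_0$.

Suppose first that $x_0$ is not pendant. By \eqref{schur}, and by \eqref{weight} applied to loops in $\Omega\setminus M(\eta')$,
\begin{align*}
\sum_\omega\mathsf p(\omega)\,\mathsf F_\Omega\big(M(\omega)\cup M(\eta')\big)
&=\mathsf F_\Omega(M(\eta'))\,G_{\Omega\setminus M(\eta')}(x_0,x_0)\\
&=G_\Omega(x_0,x_0)\,\mathsf F_{\Omega\setminus\{x_0\}}(M(\eta')).
\end{align*}
If $x_0$ is pendant, then $\omega$ is trivial and the same identity holds. By induction, the total weight is $\mathsf p(\gamma)\,\mathsf F_\Omega(\{x_0,\dots,x_{k-1}\})$. This is the probability that the loop erasure of the chain equals $\gamma$.
\end{proof}

\subsection{An escape estimate}
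Let $Y$ and $Y'$ be independent simple random walks from $0$, stopped on leaving $B_r$, and let $\gamma$ be the loop erasure of $Y'$. We use the following result of Masson~\cite[\S5]{Ma} (see also~\cite[\S3]{BM}): for $\eps>0$ and $1\le m\le r/2$,
\begin{equation}\label{masson}
\P\big(Y\mbox{ avoids the part of $\gamma$ after its last visit to }B_m\big)\le Cr^\eps(m/r)^{3/4}.
\end{equation}
Our walk is absorbed only with some probability when it meets a branch. The next lemma shows that this does not worsen the exponent.

\begin{lemma}\label{L:soft}
Let $\vartheta:=1-p^2/2$, and let $|Y\cap\gamma|$ be the number of distinct common points. Then $\E\,\vartheta^{|Y\cap\gamma|}\le Cr^{-\alpha}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Fix $\gamma$, a point $x\in\gamma$ and a ball $B(x,m)\subset B_r$. Run a simple random walk from $x$ until it leaves this ball, and let $I$ count the points of $\gamma\cap B(x,m)$ that it visits. We claim that
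\begin{equation}\label{beur}
\E_x\vartheta^I\le Cm^{-2/5}.
\end{equation}
In each dyadic annulus around $x$, the walk surrounds $x$, and hence meets $\gamma$, with conditional probability at least $c$. This proves \eqref{beur} with some exponent $c_0>0$ in place of $2/5$.

Now take $K$ large and consider the walk from distance $2K^i$ to distance $K^{i+1}/2$. By the Beurling estimate~\cite[\S6.8]{LL}, it misses the part of $\gamma$ between these radii with probability at most $CK^{-1/2}$. If it hits that part at a point $x'$, apply the preliminary bound in $B(x',K^i/2)$. The points of the annulus $K^i<|y-x|<K^{i+1}$ thus contribute a conditional factor of at most $CK^{-1/2}+CK^{-c_0i}$. This is at most $K^{-2/5}$ for large $K$ and all large $i$, and \eqref{beur} follows by multiplication.

\smallskip
\emph{Step 2: all common points lie in $B_{r/16}$.} We may assume that $r$ is large. Let $m\le r/16$ be the dyadic number such that the farthest common point satisfies $m\le|x|<2m$; take $m=1$ if the only common point is $0$.

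Apply \eqref{beur} first in $B_{m/2}$, and then in the ball of radius $m/4$ around the first common point in $\{m\le|x|<2m\}$. These balls are disjoint, so we gain a factor $Cm^{-4/5}$. After next leaving $B_{4m}$, the walk must avoid the part of $\gamma$ following its last visit to $B_{8m}$. By Harnack's inequality, the probability of this is at most $C$ times the corresponding probability from the origin. By \eqref{masson}, the present case contributes at most
$$
C\sum_{m\ \rm dyadic}m^{-4/5}r^\eps(m/r)^{3/4}\le Cr^{-3/4+\eps}.
$$

\smallskip
\emph{Step 3: some common point lies outside $B_{r/16}$.} Divide the points outside $B_{r/16}$ into the layers $\rho\le r-|x|<2\rho$ with $\rho\ge1$ dyadic, including the points with $r-|x|<1$ in the first layer.

The walks $Y$ and $Y'$ meet in a given layer with probability at most $C(\rho/r)^{1/2}$. To see this, assume that $\rho\le r/4$. Except with that probability, they enter the layer at points more than $2\sqrt{\rho r}$ apart. By the gambler's ruin estimate, each then moves a distance $\sqrt{\rho r}$ before leaving $B_r$ with probability at most $C(\rho/r)^{1/2}$.

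Apply \eqref{beur} in $B_{r/64}$. Then use Harnack's inequality and the preceding bound for the probability of hitting $\gamma$ in the layer. Finally, apply \eqref{beur} in the ball of radius $\rho/64$ around the hitting point. The contribution is at most
$$
Cr^{-2/5}\sum_{\rho\le r\ \rm dyadic}(\rho/r)^{1/2}\rho^{-2/5}\le Cr^{-4/5}.
$$
Choosing $\eps=3/4-\alpha$ completes the proof.
\end{proof}

\subsection{Paths in the tree}

\begin{lemma}\label{L:conn}
Let $r\ge1$. Let $\T'$ be either $\T$ or the random spanning tree of a finite network obtained from $(\Z^2,J)$ by identifying vertices outside $B(x,r)$.
\begin{enumerate}
\item[(i)] The probability that $x$ and $y$ are not joined by a path of $\T'$ inside $B(x,r)$ is at most $C|x-y|r^{-\alpha}$.
\item[(ii)] For vertices $z,z'$ outside $B(x,r)$, the probability that the path from $z$ to $z'$ contains $x$ is at most $CR_{\rm eff}(z,z')\,r^{-\alpha}$.
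\end{enumerate}
\end{lemma}

\begin{proof}
(i) The claim is trivial if $|x-y|\ge r/2$. Otherwise, take a union bound along a shortest lattice path from $x$ to $y$ and use (T1) in balls of radius $r/2$. It then suffices to bound by $Cr^{-\alpha}$ the probability that $0$ and $\mathbf e$ are not joined inside $B_r$ in $\T_{B_r}$.

Let $J^r:=\kappa(\kappa-\Delta_{B_r})^{-1}$, where $\Delta_{B_r}$ is the Dirichlet Laplacian. This is the step kernel when the underlying chain is killed on leaving $B_r$. We have $J^r\le J_{B_r}$, both entrywise and as quadratic forms. By the transfer current theorem, the edges of $\T_{B_r}$ inside $B_r$ form a determinantal process with kernel
$$
\sqrt{J_eJ_{e'}}\,\big\langle\partial e,(I-J_{B_r})^{-1}\partial e'\big\rangle,
$$
where $J_e$ is the conductance of $e$ and $\partial e$ is its incidence vector.

Replacing $(I-J_{B_r})^{-1}$ by $(I-J^r)^{-1}$ decreases the kernel. This makes the process stochastically smaller, since determinantal measures are monotone in their kernels among positive contractions~\cite{BBL,Ly}. Replacing the conductances by those of $J^r$ is then an independent thinning. It therefore suffices to treat the tree associated with $J^r$.

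Start Wilson's algorithm for this tree at $0$. Let $\eta$ be the resulting partial loop erasure, and let $\bar\eta$ be the lattice path obtained by deleting its visits to pendant vertices. By Lemma \ref{L:cao}, the loop erasure of $\bar\eta$ has the law of $\gamma$.

Fix $\bar\eta$, a point $y\in\bar\eta\cap B_r$, and the positions in $\eta$ of all pendant vertices other than $\hat y$. If $\hat y$ is absent, inserting it at the first visit to $y$ multiplies \eqref{weight} by at least $p$, because of \eqref{schur}. So $\hat y$ is present with conditional probability at least $p/2$. Given $\gamma$, the set $\{y:\hat y\in\eta\}$ thus dominates an independent selection of the points of $\gamma\cap B_r$ with density $p/2$.

The chain started from $\mathbf e$ goes to $\hat y$ at its first visit to $y$ with probability $p$. Hence it leaves $B_r$ without joining the first branch with probability at most $C\,\E\,\vartheta^{|Y\cap\gamma|}$. Here the constant accounts for the exit point and for moving the starting point to $0$. Lemma \ref{L:soft} now gives (i).

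\smallskip
(ii) Consider first a finite network. Deleting an edge $xy$ of the path from $z$ to $z'$ leaves a two-component forest that separates $z$ from $z'$ and $x$ from $y$. The two-component forests separating $z$ from $z'$ are the spanning trees of the network in which $z$ and $z'$ are identified. Their total weight is $R_{\rm eff}(z,z')$ times that of the original trees. Applying (i) in this network, we find that $xy$ lies on the path with probability at most
$$
CJ(y-x)\,R_{\rm eff}(z,z')\,|x-y|\,r^{-\alpha}.
$$
Sum over $y$. The assertion for $\T$ follows by taking the limit along $\T_\Lambda$.
\end{proof}

Let $A(x,r)$ be the event that $\T$ contains a path through $x$ which lies in $B(x,2r)$ and has both ends outside $B(x,r)$. This event is increasing and depends only on the edges in $B(x,2r)$. We estimate it by a version of Schramm's net argument~\cite{Sch}.

\begin{lemma}\label{L:arm}
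For $r\ge1$, one has $\P(A(x,r))\le Cr^{-\alpha}$.
\end{lemma}

\begin{proof}
Fix a small $\eps>0$ and put $b:=\lceil r^{1-\eps}\rceil$. Let $\mathcal N$ consist of the points of $b\Z^2$ whose distance from $x$ lies between $r/2$ and $3r$, and let $\mathcal S$ be the subtree of $\T$ spanned by $\mathcal N$. There are at most $Cr^{4\eps}$ pairs of points in $\mathcal N$, so Lemma \ref{L:conn}(ii) gives
$$
\P(x\in\mathcal S)\le Cr^{4\eps-\alpha}\log r.
$$

By the commute time identity on the torus $(\Z/b\Z)^2$, the $J$-walk from any point hits $b\Z^2$ after at most $Cb^2\log b$ steps on average. Except with probability $O(r^{-10})$, it therefore does so within $r^{2-\eps}$ steps, and it moves less than $r/2$ during that time. By (T2) and a union bound, except with probability $O(r^{-8})$, every point of $B(x,2r)\setminus B(x,r)$ is joined to $\mathcal S$ by a branch that avoids $x$. On this event, $A(x,r)$ implies $x\in\mathcal S$. The lemma follows because $\eps>0$ and $\alpha<3/4$ are arbitrary.
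\end{proof}

\subsection{The upper bound}
Fix $z\ne0$ and a large $r$. Let $G$ be the event that the path from $0$ to $z$ in $\T$ stays in $B_r$, and that every edge of $\T$ meeting $B_r$ has Euclidean length and delay at most $\log^2r$. By Lemma \ref{L:conn}(i), (T4) and the exponential tails of $\mu$,
$$
\P(G^c)\le C|z|r^{-\alpha}.
$$
Let $N_z$ be the number of interior vertices of the path. As in~\cite{BM}, we estimate its moments.

For distinct points $x_1,\dots,x_k\in B_r\setminus\{0,z\}$, let $\rho_i$ be the distance from $x_i$ to the nearest other point among $0,z,x_1,\dots,x_k$. If $G$ occurs and all these points lie on the path, then $A(x_i,\rho_i/5)$ occurs whenever $\rho_i\ge5\log^2r$. The balls $B(x_i,2\rho_i/5)$ are disjoint. Hence (T3) and Lemma \ref{L:arm} give
$$
\E\big[N_z(N_z-1)\cdots(N_z-k+1);G\big]\le(C\log^2r)^k\sum_{x_1,\dots,x_k}\prod_{i=1}^k\rho_i^{-\alpha}.
$$

Split the sum according to the map that sends each $x_i$ to its nearest other point. Breaking ties by a fixed order on pairs, we ensure that this map has no cycles other than two-cycles. Summing over a leaf gives a factor of at most $Cr^{2-\alpha}$. Once all leaves have been removed in turn, each two-cycle gives at most
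$$
Cr^2\sum_{0<|y|<2r}|y|^{-2\alpha}\le Cr^{2(2-\alpha)}.
$$
Thus the whole sum is at most $C_kr^{k(2-\alpha)}$.

On $G$ we have $D(0,z)\le(N_z+1)\log^2r$. Markov's inequality with large $k$ yields, for every $\eps>0$,
$$
\P\big(D(0,z)\ge r^{2-\alpha+\eps}\big)\le C|z|r^{-\alpha}.
$$
Insert this into \eqref{ell}, using $\E[\tau|\xi|]<\infty$ and the exponential tail of $\tau$. Letting $\alpha\uparrow3/4$ and $\eps\downarrow0$, we obtain $\P(\ell\ge s)\le s^{-3/5+o(1)}$.

\subsection{The lower bound}
Let $\mathcal U$ be the nearest-neighbor uniform spanning tree of $\Z^2$, with graph distance $d_{\mathcal U}$. It is one-ended, and its planar dual has the same law~\cite{BLPS}. Let $M_r$ be the number of steps that the ray from $0$ to infinity in $\mathcal U$ takes to leave $[-r,r]^2$. By~\cite[(1.1), Lemma 2.1 and Theorem 2.7]{BCK},
\begin{equation}\label{BCK}
\E M_r\le Cr^{5/4},\qquad\P\big(M_r<r^{5/4}/K\big)\le Ce^{-cK^4}\quad(K\ge1).
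\end{equation}

In particular, $\E(M_{Kr}-M_r)\ge cr^{5/4}$ for a large fixed $K$. Every vertex counted by this difference separates from infinity a subtree of diameter at least $r$. By translation invariance, a given vertex has this property with probability at least $cr^{-3/4}$.

Apply this to the dual tree. The dual edge that cuts off such a subtree crosses a primal edge whose cycle surrounds the subtree. By symmetry, the path from $0$ to $\mathbf e$ in $\mathcal U$ therefore has diameter at least $r$ with probability at least $cr^{-3/4}$. This path is the union of initial segments of the rays from $0$ and from $\mathbf e$. The second estimate in \eqref{BCK} then gives, for large $r$,
\begin{equation}\label{low}
\P\big(d_{\mathcal U}(0,\mathbf e)\ge r^{5/4}/\log r\big)\ge cr^{-3/4}.
\end{equation}

Finally, $D(0,\mathbf e)$ has the law of the duration of the partial loop erasure of the chain run from $\hat{\mathbf e}$ to $\hat0$. By Lemma \ref{L:cao} and Wilson's algorithm on the lattice with pendant vertices, erasing its remaining loops produces a copy of the path from $\mathbf e$ to $0$ in $\mathcal U$, with two pendant edges attached. Thus $D(0,\mathbf e)$ stochastically dominates a sum of $d_{\mathcal U}(0,\mathbf e)$ independent exponential variables of rate $4+\kappa$. Restricting \eqref{ell} to the event $\xi=\mathbf e$ and using \eqref{low}, we conclude that
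$$
\P(\ell\ge s)\ge c\,\P\big(D(0,\mathbf e)\ge s\big)\ge s^{-3/5-o(1)}.
$$
This completes the proof of Proposition \ref{P:tail}. \qed

\begin{thebibliography}{99}

\bibitem{BCK} M.~T.~Barlow, D.~A.~Croydon and T.~Kumagai, Quenched and averaged tails of the heat kernel of the two-dimensional uniform spanning tree, Probab. Theory Related Fields 181 (2021); arXiv:2104.03462.

\bibitem{BM} M.~T.~Barlow and R.~Masson, Exponential tail bounds for loop-erased random walk in two dimensions, Ann. Probab. 38 (2010), 2379--2417.

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, Uniform spanning forests, Ann. Probab. 29 (2001), 1--65.

\bibitem{BT} T.~Bodineau and A.~Teixeira, Interface motion in random media, Comm. Math. Phys. 334 (2015), 843--865.

\bibitem{BBL} J.~Borcea, P.~Br\"and\'en and T.~M.~Liggett, Negative dependence and the geometry of polynomials, J. Amer. Math. Soc. 22 (2009), 521--567.

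\bibitem{Cao} S.~Cao, Scaling limits of loop-erased Markov chains on resistance spaces via a partial loop-erasing approach, Adv. Math. 435 (2023).

\bibitem{Dh} D.~Dhar, Self-organized critical state of sandpile automaton models, Phys. Rev. Lett. 64 (1990), 1613--1616.

\bibitem{DDS} N.~Dirr, P.~W.~Dondl and M.~Scheutzow, Pinning of interfaces in random media, Interfaces Free Bound. 13 (2011), 411--421.

\bibitem{DS} P.~W.~Dondl and M.~Scheutzow, Positive speed of propagation in a semilinear parabolic interface model with unbounded random coefficients, Netw. Heterog. Media 7 (2012), 137--150.

\bibitem{FLW} A.~A.~Fedorenko, P.~Le Doussal and K.~J.~Wiese, Field theory conjecture for loop-erased random walks, J. Stat. Phys. 133 (2008), 805--812.

\bibitem{Fi} D.~S.~Fisher, Sliding charge-density waves as a dynamic critical phenomenon, Phys. Rev. B 31 (1985), 1396--1427.

\bibitem{FL} H.~Fukuyama and P.~A.~Lee, Dynamics of the charge-density wave. I. Impurity pinning in a single chain, Phys. Rev. B 17 (1978), 535--541.

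\bibitem{Ga} A.~Gabrielov, Abelian avalanches and Tutte polynomials, Physica A 195 (1993), 253--274.

\bibitem{Gr} G.~Gr\"uner, The dynamics of charge-density waves, Rev. Mod. Phys. 60 (1988), 1129--1181.

\bibitem{KM} D.~C.~Kaspar and M.~Mungan, Exact results for a toy model exhibiting dynamic criticality, Ann. Henri Poincar\'e 16 (2015); arXiv:1311.5975.

\bibitem{Ke} R.~Kenyon, The asymptotic determinant of the discrete Laplacian, Acta Math. 185 (2000), 239--286.

\bibitem{LL} G.~F.~Lawler and V.~Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{LR} P.~A.~Lee and T.~M.~Rice, Electric field depinning of charge density waves, Phys. Rev. B 19 (1979), 3970--3980.

\bibitem{LeP} L.~Levine and Y.~Peres, The looping constant of $\Z^d$, Random Structures Algorithms 45 (2014), 1--13.

\bibitem{Ly} R.~Lyons, Determinantal probability: basic properties and conjectures, Proc. International Congress of Mathematicians, Seoul, 2014, Vol. IV, 137--161.

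\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{LPS} R.~Lyons, Y.~Peres and O.~Schramm, Markov chain intersections and the loop-erased walk, Ann. Inst. H. Poincar\'e Probab. Statist. 39 (2003), 779--791.

\bibitem{MD} S.~N.~Majumdar and D.~Dhar, Equivalence between the Abelian sandpile model and the $q\to0$ limit of the Potts model, Physica A 185 (1992), 129--145.

\bibitem{Ma} R.~Masson, The growth exponent for planar loop-erased random walk, Electron. J. Probab. 14 (2009), 1012--1073.

\bibitem{Mi} A.~A.~Middleton, Asymptotic uniqueness of the sliding state for charge-density waves, Phys. Rev. Lett. 68 (1992), 670--673.

\bibitem{NF} O.~Narayan and D.~S.~Fisher, Critical behavior of sliding charge-density waves in $4-\epsilon$ dimensions, Phys. Rev. B 46 (1992), 11520--11549.

\bibitem{NM} O.~Narayan and A.~A.~Middleton, Avalanches and the renormalization group for pinned charge-density waves, Phys. Rev. B 49 (1994), 244--256.

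\bibitem{PP} R.~Pemantle and Y.~Peres, Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures, Combin. Probab. Comput. 23 (2014), 140--160.

\bibitem{Sch} O.~Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, Israel J. Math. 118 (2000), 221--288.

\bibitem{WF} K.~J.~Wiese and A.~A.~Fedorenko, Depinning transition of charge-density waves: mapping onto $O(n)$ symmetric $\phi^4$ theory with $n\to-2$ and loop-erased random walks, Phys. Rev. Lett. 123 (2019), 197601.

\end{thebibliography}

\end{document}
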